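\documentclass[letterpaper,leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[height=9in,width=5.9in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\uno}[1]{\mathbf{1}_{#1}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{Local Brownian property of nonlinear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

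\begin{abstract}
Let $u(t,x)$ solve the stochastic heat equation $\p_tu=\frac12\p_x^2u+\sigma(u)\xi$, where $\xi$ is space-time white noise. For $\sigma(u)=u$ the logarithm of $u$ solves the KPZ equation and is known to be locally Brownian in space. We prove that the same holds for every $\sigma$: where $\sigma$ is $C^2$ and non-zero, $x\mapsto\int^{u(t,x)}dz/\sigma(z)$ is locally absolutely continuous with respect to Brownian motion, for any initial data. For systems of equations we find the exact criterion. The law of $u(t,\cdot)$ is absolutely continuous with respect to that of the diffusion with covariance $a=\sigma\sigma^\top$ if $a^{-1}$ is locally a Hessian, and it is singular on the paths which visit a point where this condition fails. For uniformly elliptic Hessian systems the two laws are equivalent. The proofs use neither exact solvability nor an invariant measure.
\end{abstract}

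\maketitle

\section{Introduction and statement of the results}

The \emph{KPZ equation}
\begin{equation}\label{eq:kpz}
\p_t\ch=-\tfrac12(\p_x\ch)^2+\tfrac12\p_x^2\ch+\xi,
\end{equation}
with $\xi$ a space-time white noise, is the basic continuum description of a growing interface \cite{KPZ}. Its solution is defined as $\ch=-\log u$, where $u$ solves the It\^o equation $\p_tu=\frac12\p_x^2u-u\xi$. Brownian motion is invariant for \eqref{eq:kpz} up to a height shift \cite{BG}, and the \emph{local Brownian property} is the principle that at positive times all other solutions resemble this one on bounded intervals.

Quastel and Remenik \cite{QR} showed that the narrow wedge solution differs from the equilibrium one by a function of finite variation. Corwin and Hammond \cite{CH} then obtained the property in its strong form, absolute continuity with respect to the Brownian law, by embedding that solution in a Gibbsian line ensemble. On the circle, absolute continuity for general data follows from Brownian invariance and the strong Feller property \cite{HM}, and Gu and Komorowski \cite{GK} have recently proved it for the invariant measure of \eqref{eq:kpz} perturbed by a smooth potential. There are also precise results for the long time limits, the Airy line ensemble \cite{Dau} and the KPZ fixed point \cite{SV,TS}. All these proofs start from an exact structure, either an explicit invariant measure or a Brownian Gibbs property.

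It is natural to ask whether the local Brownian property depends on this structure. If the coefficient $-\frac12$ in \eqref{eq:kpz} is replaced by a function $\lambda(\ch)$ of the height, the structure is in general lost. The Hopf-Cole transformation survives: if $\Phi''=2\lambda\Phi'$, then $u=\Phi(\ch)$ formally solves the \emph{nonlinear stochastic heat equation}
\begin{equation}\label{eq:she}
\p_tu=\tfrac12\p_x^2u+b+\sigma(u)\xi
\end{equation}
with $b=0$ and $\sigma=\Phi'\circ\Phi^{-1}$. This is the classical equation of \cite{Walsh}. It is known that $x\mapsto u(t,x)$ has quadratic variation $\int\sigma(u)^2dx$, that its small increments are to leading order $\sigma(u)$ times Brownian increments \cite{PT,FKM}, and that this expansion can be continued to higher order \cite{HP}. These facts do not decide absolute continuity, because the first correction to the Gaussian approximation just fails to lie in the Cameron-Martin space. The Girsanov method of \cite{MRS} for Burgers equations stops at the same threshold. To our knowledge it was not known, for general $\sigma$, whether $u(t,\cdot)$ is even a semimartingale.

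We answer the question for \eqref{eq:she}, and for systems of such equations, where the answer turns out to depend on $\sigma$. Let $\xi$ have $d$ independent components, which are white noises for a filtration $(\cf_t)$, and let $\sigma:\rr^d\to\rr^{d\times d}$ be continuous. Let $b$ be any progressively measurable field which is almost surely locally square integrable. A \emph{solution on} an open interval $J$ is a continuous adapted $\rr^d$-valued field on $(0,\infty)\times J$ which satisfies \eqref{eq:she}, in the It\^o sense, against smooth compactly supported test functions. We impose no initial or boundary condition and we do not assume uniqueness. In particular narrow wedge data are allowed.

Put $a=\sigma\sigma^\top$, let $\co\subseteq\rr^d$ be an open set on which $a$ is $C^2$ and positive definite, and write $g=a^{-1}$ there. For $I=[x_0,x_1]$, the role of Brownian motion is played by the diffusion
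\[dU(x)=a(U(x))^{1/2}\,dB(x),\qquad x\in I.\]
We denote by $\bD_I$ the $\sigma$-finite measure on $C(I,\co)$ obtained by starting it from Lebesgue measure on $\co$ and discarding the paths which leave $\co$. Define
\begin{equation}\label{eq:S}
\cs=\big\{z\in\co:\ \p_kg_{ij}(z)=\p_ig_{kj}(z)\ \text{ for all }i,j,k\big\}.
\end{equation}
By the Poincar\'e lemma, $\cs=\co$ if and only if $g$ is locally the Hessian of a function. Our main result identifies the Lebesgue decomposition of the law of the solution.

\begin{thm}\label{thm:main}
Let $u$ be a solution of \eqref{eq:she} on $J$. Fix $t>0$ and a compact interval $I\subset J$, and let $\nu$ be the law of $u(t,\cdot)|_I$.
\begin{enumerate}
\item[(i)] The restriction of $\nu$ to $C(I,\cs)$ is absolutely continuous with respect to $\bD_I$.
\item[(ii)] The restriction of $\nu$ to $C(I,\co)\setminus C(I,\cs)$ is singular with respect to $\bD_I$.
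\end{enumerate}
\end{thm}

When $d=1$ the condition in \eqref{eq:S} is empty, so every scalar equation is locally Brownian.

\begin{thm}\label{thm:scalar}
In the setting of Theorem \ref{thm:main}, suppose that $d=1$ and that $\sigma$ is $C^2$ and non-zero on an open interval $\co$. Let $\ch(t,x)=\int_{z_0}^{u(t,x)}dz/\sigma(z)$, where $z_0\in\co$. Then, on the event $\{u(t,I)\subset\co\}$, the law of $\ch(t,\cdot)|_I$ is absolutely continuous with respect to that of a standard Brownian motion started from Lebesgue measure. If the event has probability one, $\ch(t,\cdot)|_I$ is a standard Brownian motion plus a random function in $H^1(I)$.
\end{thm}

Thus all almost sure properties of Brownian paths pass to $\ch(t,\cdot)$. It has a jointly continuous local time and no points of increase, for instance. Besides \eqref{eq:kpz} and its height dependent versions, the theorem covers the density of super-Brownian motion, $\sigma(u)=\sqrt u$, for which $2\sqrt{u(t,\cdot)}$ is locally Brownian where it is positive. It also covers the Fisher-KPP equation with Wright-Fisher noise.

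Both cases of Theorem \ref{thm:main} occur among standard systems. For the multi-type stepping stone model, $a^{ij}=u^i(\delta_{ij}-u^j)$ and $g$ is the Hessian of the negative entropy on the open simplex, so we are in case (i). For mutually catalytic branching \cite{DP}, $a$ is $u^1u^2$ times the identity and $\cs$ is empty. Its law is therefore singular on any interval where both types are present throughout, although it has the right quadratic variation. Formally, in normal coordinates for the metric $g$, the system \eqref{eq:she} is to leading order a coupled KPZ equation, and \eqref{eq:S} becomes the trilinear condition under which such equations preserve Brownian motion \cite{FH}. We will not use this.

Under global assumptions we can say more. Call $\sigma$ \emph{regular} if it is $C^2$ and $\sigma$, $\sigma^{-1}$, $D\sigma$ and $D^2\sigma$ are bounded. In this case we take $\co=\rr^d$.

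\begin{thm}\label{thm:equiv}
Suppose that $\sigma$ is regular, $g$ is a Hessian and $b=0$. Let $u$ be the mild solution on $\rr$ started from a bounded measurable function or a finite measure. Then, for every $t>0$ and every compact interval $I$, the law of $u(t,\cdot)|_I$ and $\bD_I$ have the same null sets. Moreover, there are a Brownian motion $B$ and a process $\beta$, adapted to the filtration of $x\mapsto u(t,x)$, such that
\[d_xu(t,x)=\beta(x)\,dx+\sigma(u(t,x))\,dB(x),\qquad\ee\int_I|\beta(x)|^2dx\le C|I|,\]
with $C$ independent of $I$. In particular, the relative entropy of $u(t,\cdot)|_I$ with respect to the driftless diffusion with the same initial law is at most a constant times $|I|$.
\end{thm}

Unlike in \cite{QR}, the Brownian motion in these results is not identified with another solution of the equation. We also make no claim at points where $\sigma$ degenerates.

The idea of the proof is to treat $x$ as time and to show that $u(t,\cdot)$ has a square integrable drift. We estimate conditional expectations given $u(t,y)$, $y\le x$, by integrating by parts along variations of the noise which leave these values exactly unchanged. Each dyadic scale could contribute a term of order one to the drift, coming from the three-point function. On $\cs$ this term vanishes, because
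\begin{equation}\label{eq:alg}
k_1^2k_2^2+k_2^2k_3^2+k_3^2k_1^2=\tfrac14\big(k_1^2+k_2^2+k_3^2\big)^2\qquad\text{when }k_1+k_2+k_3=0.
\end{equation}
Off $\cs$ it survives, and a cubic statistic detects it.

Several ingredients have precedents. Integration by parts along adapted variations is due to Bismut \cite{Bis}, and feedback controls which blow up at the final time are familiar from Harnack inequalities \cite{Wang}. Gu and Quastel \cite{GQ} used Gaussian integration by parts and a three-point cancellation to prove Brownian invariance for \eqref{eq:kpz}. Polynomial statistics have been used to prove singularity for $\Phi^4_3$ and related equations, see \cite{HKN}.

\section{Proofs}

We first reduce the problem to regular coefficients. The key result is the bound on conditional expectations in Proposition \ref{prop:key}, which takes up Sections \ref{sec:var}--\ref{sec:key}. Section \ref{sec:cubic} treats the singular part, and the theorems are deduced in Section \ref{sec:end}.

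\subsection{Preliminaries}
Let $\cl=\p_s-\frac12\p_y^2$, and let $P_s$ be the heat semigroup, with kernel $p_s$. For $z=(s,y)$ write $p(z)=p_s(y)\uno{s>0}$, $|z|=|s|^{1/2}+|y|$ and $\la z\ra=1+|z|$. Primes on functions denote spatial derivatives, and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. Define
\[\Gamma^{ijk}=\sum_la^{kl}\,\p_la^{ij}.\]
Since $\p_rg_{mn}=-\sum g_{mi}g_{nj}g_{rk}\Gamma^{ijk}$, the set $\cs$ consists of the points where $\Gamma$ is symmetric in all three indices.

Except in Proposition \ref{prop:loc} and in the proofs of Theorems \ref{thm:main} and \ref{thm:scalar}, $\sigma$ is regular, $b=0$ and $u$ is the mild solution on $\rr$. We consider two kinds of initial data. \emph{Deterministic} data are those of Theorem \ref{thm:equiv}. To define \emph{diffusive} data, translate so that $I=[2,L-1]$ and let $u(0,\cdot)=f$, where
\begin{equation}\label{eq:f}
df(x)=\uno{[0,L]}(x)\,\sigma(f(x))\,dB(x),\qquad f(0)=0,
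\end{equation}
and $B$ is an $\cf_0$-measurable Brownian motion. The law $\mu$ of $f|_I$ is equivalent to $\bD_I$, because $f(2)$ has a positive density. By the Burkholder-Davis-Gundy (BDG) inequality, for every $q<\infty$,
\begin{equation}\label{eq:holder}
\|u(z)-u(z')\|_q\le C_q|z-z'|^{1/2}.
\end{equation}
This holds at all times for diffusive data. For deterministic data it holds at times in $[t/2,t]$, with a constant depending on $t$.

We will often cut off a stochastic convolution away from its source. Let $\cl Z=F\xi$ on a time interval of length $T$, with zero initial data and $F$ adapted, and let $K=\sup_z\|F(z)\|_4$. Since
\begin{equation}\label{eq:dp}
\int_{|z|>\ell}p'(z)^2dz\le C\ell^{-1},
\end{equation}
BDG gives
\begin{equation}\label{eq:Z}
\|Z(z)\|_4\le CT^{1/4}K,\qquad\|Z'(z)\|_4\le C\ell^{-1/2}K,
\end{equation}
the second bound provided $F$ vanishes within distance $\ell$ of $z$. If $\zeta$ is a smooth cutoff and $F$ vanishes within distance $\ell$ of $\{\zeta\ne1\}$, then
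\begin{equation}\label{eq:cut}
\cl(\zeta Z)=F\xi+(\cl\zeta)Z-\zeta'Z'.
\end{equation}
By \eqref{eq:Z} the last two terms are locally square integrable functions.

The next lemma is standard. Its first part is proved by a variant of the argument of \cite{FP}, and its second part as in \cite{FKM}.

\begin{lem}\label{lem:basic}
For $t>0$, the vector $u(t,x)$ has a density. The quadratic variation of $u(t,\cdot)$ along dyadic partitions converges in probability to $\int a(u(t,x))\,dx$.
\end{lem}

\begin{proof}
Let $U_\delta=P_\delta u(t-\delta)(x)+\sigma(u(t-\delta,x))\int_{t-\delta}^t\int p_{t-s}(x-y)\,\xi(ds\,dy)$. Given $\cf_{t-\delta}$, both $U_\delta$ and $U_{2\delta}$ are Gaussian, with covariances bounded below by a multiple of $\delta^{1/2}$. By \eqref{eq:holder} their means differ by $O(\delta^{1/2})$ and their covariances by $O(\delta^{3/4})$ in $L^2$. Their laws are therefore within $C\delta^{1/4}$ in total variation. So the law of $u(t,x)$ is a limit in total variation of absolutely continuous laws.

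Next let $\cl X=\xi$, $X(0)=0$. The kernel $p_{t-s}(x+\ep-y)-p_{t-s}(x-y)$ has $L^2$ norm $O(\ep^{1/2})$. By \eqref{eq:dp}, its part at distance more than $2\ep^{1/2}$ from $(t,x)$ has norm $O(\ep^{3/4})$. Replacing $\sigma(u)$ by $\sigma(u(t-4\ep,x))$ in the remaining part and using \eqref{eq:holder}, we get
\[\big\|u(t,x+\ep)-u(t,x)-\sigma(u(t,x))\big(X(t,x+\ep)-X(t,x)\big)\big\|_2\le C\ep^{3/4}.\]
The claim follows because $X(t,\cdot)$ is a standard Brownian motion plus a smooth function.
\end{proof}

\subsection{Localization}

\begin{prop}\label{prop:loc}
Let $u$ be any solution of \eqref{eq:she} on $J\supset I$, and let $K\subset\rr^d$ be compact. Suppose $\tilde\sigma$ is regular and equals $\sigma$ near $K$. Let $\tilde u$ be the mild solution with coefficient $\tilde\sigma$, no drift, and initial data of either kind. Then for any $t,\tilde t>0$ the law of $u(t,\cdot)|_I$, restricted to $C(I,K)$, is absolutely continuous with respect to the law of $\tilde u(\tilde t,\cdot)|_I$.
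\end{prop}

\begin{proof}
Let $K'\supset K$ be an open set on which $\sigma=\tilde\sigma$, and let $I_\delta$ be the closed $\delta$-neighborhood of $I$. By continuity it is enough to work, for each small $\delta$, on the event $E$ that $u\in K'$ on $[t-\delta,t]\times I_\delta$. All equations below start at time $t-\delta$. Let $\tau$ be the minimum of $t$ and the first time $s\ge t-\delta$ at which $u(s,I_\delta)\not\subset K'$. Let $R_n=[t-\delta_n,t]\times I_{\delta_n}$, where $\delta_n=\delta/(n+2)$.

Put $F_0=\uno{I_\delta}\uno{s<\tau}\,\sigma(u)$ and $b_0=\uno{I_\delta}\uno{s<\tau}\,b$. Let $Z_0$ solve $\cl Z_0=b_0+F_0\xi$, starting from an independent copy of $\tilde u(\tilde t-\delta,\cdot)$. Up to time $\tau$, $u-Z_0$ is a bounded solution of the heat equation inside $I_\delta$, so it is smooth there. Take a smooth $\zeta_0$ which equals one on $R_0$, and vanishes near $s=t-\delta$ and near the complement of $I_\delta$. Then
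\[c_0=b_0+\uno{s<\tau}\,\cl\big(\zeta_0(u-Z_0)\big)\]
is adapted and almost surely in $L^2$. The solution of $\cl u_0=c_0+F_0\xi$ with the same initial data as $Z_0$ agrees with $u$ on $R_0$ up to time $\tau$.

We now correct the noise coefficient outside $R_0$. Set $F_1=\uno{s<\tau}\tilde\sigma(u_0)-F_0$, and for $n\ge1$ define
\[\cl Z_n=F_n\xi,\qquad u_n=u_{n-1}+\zeta_nZ_n,\qquad F_{n+1}=\uno{s<\tau}\big(\tilde\sigma(u_n)-\tilde\sigma(u_{n-1})\big).\]
Here $Z_n$ starts from zero, and $\zeta_n\in[0,1]$ vanishes on $R_n$ and equals one outside the rectangle halfway between $R_n$ and $R_{n-1}$. By induction $F_n$ vanishes on $R_{n-1}$. If $\delta$ is small, \eqref{eq:Z} gives $\sup_z\|F_n(z)\|_4\le C2^{-n}$. The drift $c_n$ produced by $\zeta_n$ in \eqref{eq:cut} has norm at most $C_\delta n^C2^{-n}$ in $L^2(\Omega\times[t-\delta,t]\times\rr)$. Hence $u_n$ converges to a solution of
\[\cl u_\infty=c+\uno{s<\tau}\tilde\sigma(u_\infty)\xi,\]
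where $c=\sum_{n\ge0}c_n$ is adapted and almost surely in $L^2$. On $E$ we have $u_\infty(t,\cdot)=u(t,\cdot)$ on $I$.

Let $c^{(m)}$ be $c$ switched off when $\int\!\!\int|c|^2$ reaches $m$. Let $u^{(m)}$ solve $\cl u^{(m)}=c^{(m)}+\tilde\sigma(u^{(m)})\xi$ with the same initial data. By Girsanov's theorem the law of $u^{(m)}(t,\cdot)$ is equivalent to that of $\tilde u(\tilde t,\cdot)$. By pathwise uniqueness $u^{(m)}=u_\infty$ on $E\cap\{\int\!\!\int|c|^2<m\}$. Now let $m\to\infty$.
\end{proof}

\subsection{Variations which fix a half-line}\label{sec:var}

Call $\Psi$ \emph{admissible} if it is the twelfth derivative of a smooth compactly supported function. Write
\[u_{\ep,x}(\psi)=\int u(t,x+\ep y)\psi(y)\,dy,\]
and let $\cg_x$ be the $\sigma$-field generated by $u(t,y)$, $y\le x$.

\begin{prop}\label{prop:key}
Let $\Psi$ be admissible and supported in $(2,\infty)$, and let $\psi=-\Psi''$. There are $C,\ep_0>0$ such that, for $\ep\le\ep_0$ and $T=\min\{t\ep^{-2},\ep^{-1/4}\}$,
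\[\big\|\uno{u(t,x)\in\cs}\;\ee\big(u_{\ep,x}(\psi)\,\big|\,\cg_x\big)\big\|_2\le C\ep\,\min\{T,T^{-1}\}^{1/24}.\]
For diffusive data the constants are uniform in $t>0$ and $x\in[1,L-1]$. For deterministic data they depend on $t$ and are uniform in $x\in\rr$.
\end{prop}

Note that $u_{\ep,x}(\psi)$ itself is of order $\ep^{1/2}$. For deterministic data we take $\ep_0$ so small that $T=\ep^{-1/4}$ and $\ep^2T\le t/2$.

To prove the proposition we rescale, writing $u(s,y)$ for $u(t+\ep^2s,x+\ep y)$. Put $\gamma=\ep^{1/2}$ and $\Theta=1+T$, so that $\gamma\le T^{-2}$. With a new white noise, and the filtration relabelled accordingly,
\[\cl u=\gamma\sigma(u)\xi\qquad\text{on the strip }[-T,0]\times\rr.\]
We condition on $\cg=\cg_x$, which is now generated by $u(0,y)$, $y\le0$. Let
\[\bar u(s)=P_{s+T}u(-T),\qquad v=\bar u(0,0),\qquad a_0=a(v),\qqu\bar\sigma=\sigma(\bar u).\]
These are all $\cf_{-T}$-measurable. By \eqref{eq:holder} and BDG,
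\begin{equation}\label{eq:ubar}
\begin{gathered}
\|u(z)-\bar u(z)\|_q\le C\gamma T^{1/4},\qquad\|\bar u(z)-v\|_q\le C\gamma\big(T^{1/4}+|y|^{1/2}\big),\\
\|\bar u(z)-v\|_q\le C\gamma\la z\ra T^{-1/4}.
\end{gathered}
\end{equation}
For $|s|\le T/2$ the third bound comes from $\|\bar u'\|_q\le C\gamma T^{-1/4}$ and $\|\bar u''\|_q\le C\gamma T^{-3/4}$. For $|s|>T/2$ it follows from the second.

Set $\chi(s)=P_{|s|}\Psi$ and $\varphi(s)=P_{|s|}\psi$, so that $\cl\chi=-\chi''=\varphi$. By admissibility, and because $\Psi$ vanishes on $(-\infty,2]$, for each $j$ we have
\begin{equation}\label{eq:chi}
|\p_y^j\chi(z)|\le C\la z\ra^{-12},\qquad\text{and}\qquad|\p_y^j\chi(z)|\le C|s|\la z\ra^{-12}\ \text{ if }y\le2.
\end{equation}

For a random function on the line or on the strip, let $[\,\cdot\,]$ be its norm in $L^4(\Omega;L^2)$. For a field on the strip define
\[N_r(w)=\sup_z\|w(z)\|_4+\sup_{s<0}|s|^{-1/2}\big[w(s)\uno{y\le r}\big].\]
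Fix a smooth $\zeta_1:\rr\to[0,1]$ which vanishes on $(-\infty,\frac12]$ and equals one on $[\frac34,\infty)$, and put $\zeta_r(y)=\zeta_1(y/r)$. The next lemma steers a stochastic convolution to zero on a half-line by a square integrable control.

\begin{lem}\label{lem:step}
Let $0<r\le1$ and let $F$ be an adapted matrix field with $N_r(F)<\infty$. Define
\begin{gather*}
Z_-(z)=\int\frac s{s'}\,p(z-z')\uno{y'\le r}F(z')\,\xi(dz'),\qquad Z_+(z)=\int p(z-z')\uno{y'>r}F(z')\,\xi(dz'),\\
w=Z_-+\zeta_rZ_+,\qquad c=s^{-1}Z_--\zeta_r'Z_+'-\tfrac12\zeta_r''Z_+,
\end{gather*}
where $z'=(s',y')$ ranges over the strip. Then $\cl w=c+F\xi$, $w(-T)=0$, $w(0,y)=0$ for $y\le r/2$, and
\[N_{r/2}(w)\le CT^{1/4}N_r(F),\qquad[c]\le Cr^{-2}T^{1/4}\Theta^{1/2}N_r(F).\]
\end{lem}

\begin{proof}
The equation follows from $\cl Z_-=s^{-1}Z_-+\uno{y\le r}F\xi$ and \eqref{eq:cut}. Assume $N_r(F)=1$. By BDG, $\|Z_-(z)\|_4\le C|s|^{1/4}$. By BDG in the Hilbert space $L^2(\rr)$,
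\[[Z_-(s)]^2\le C\int_{-T}^s\frac{s^2}{s'^2}\,(s-s')^{-1/2}\,|s'|\,ds'\le C|s|^{3/2}.\]
This gives $N_{r/2}(Z_-)+[s^{-1}Z_-]\le CT^{1/4}$. The terms involving $Z_+$ are bounded by \eqref{eq:Z} with $\ell=r/4$.
\end{proof}

We use the lemma to solve the linearized equation. Let $r\in\{\frac12,1\}$. Suppose $w_0$ is adapted and satisfies $\cl w_0=c_0$, $[c_0]+N_r(w_0)<\infty$, and $w_0(0,y)=0$ for $y\le r$. For $n\ge1$ let $(w_n,c_n)$ be the pair given by Lemma \ref{lem:step} for $F=\gamma D\sigma(u)w_{n-1}$, with $2^{1-n}r$ in place of $r$. Here $D\sigma(u)w$ is the derivative of $\sigma$ in the direction $w$. By induction,
\begin{equation}\label{eq:cn}
N_{2^{-n}r}(w_n)+\Theta^{-1/2}[c_n]\le\big(C\gamma T^{1/4}\big)^nN_r(w_0),\qquad n\ge1.
\end{equation}
For small $\ep_0$ we have $C\gamma T^{1/4}\le\frac12$, so the series $w=\sum_{n\ge0}w_n$ and $c=\sum_{n\ge0}c_n$ converge. They satisfy
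\begin{equation}\label{eq:lin}
\cl w=c+\gamma\big(D\sigma(u)w\big)\xi,\qquad w(-T)=w_0(-T),\qquad w(0,y)=0\ \text{ for }y\le0.
\end{equation}
We call $(w,c)$ the \emph{completion} of $(w_0,c_0)$.

Put $h=\sigma(u)^{-1}c$, which is adapted. If $w(-T)=0$, then \eqref{eq:lin} says that $\gamma w$ is the derivative $\p_hu$ of the solution with respect to the noise in the direction $h$. The Gaussian integration by parts formula \cite{Bis,Nua} states that
\begin{equation}\label{eq:ibp}
\ee(\p_hG)=\ee\Big(G\int h\cdot\xi\Big).
\end{equation}
It is obtained by differentiating Girsanov's formula when $\int|h|^2$ is bounded, and then by stopping. We will apply it to products of a smooth bounded cylinder function of $u(0,\cdot)$ with bounded derivatives, a bounded $\cf_{-T}$-measurable variable, and at most one Wiener integral. The point of \eqref{eq:lin} is that $\p_h$ annihilates $\cg$-measurable cylinder functions.

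Our first application concerns the second chaos. Let $H$ be the space of deterministic scalar $L^2$ functions on the strip, with norm $|\cdot|_H$. Let $H_0$ be the closed subspace of those $e$ for which the solution of $\cl w=e$, $w(-T)=0$, vanishes on $\{0\}\times(-\infty,\frac12]$. Its orthogonal complement is the closure of
\begin{equation}\label{eq:perp}
\big\{(s,y)\mapsto P_{|s|}\psi_1(y):\ \psi_1\in C_c^\infty\big((-\infty,\tfrac12)\big)\big\}.
\end{equation}
Given $\cf_{-T}$, the noise $\eta=\bar\sigma^{-\top}\xi$ is Gaussian. For $Q\in H\otimes H$ let
\[\cj^{ij}(Q)=\int\!\!\!\int Q(z,z')\,\eta^i(dz)\,\eta^j(dz')\]
be the double Wiener-It\^o integral under this conditional law. We identify kernels with Hilbert-Schmidt operators on $H$. Then $\|\cj^{ij}(Q)\|_4\le C|Q|_{\HS}$, $\cj^{ij}(Q)=\cj^{ji}(Q^\top)$, and
\[\cj^{ij}(e\otimes\tilde e)=\eta^i(e)\eta^j(\tilde e)-\int g_{ij}(\bar u)\,e\tilde e.\]

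\begin{lem}\label{lem:chaos}
Let $T\ge1$, $e\in H_0$ and $\tilde e\in H$. Let $\Lambda$ be $\cf_{-T}$-measurable with $|\Lambda|\le1$. Then
\[\big\|\ee\big(\Lambda\cj^{ij}(e\otimes\tilde e)\,\big|\,\cg\big)\big\|_2\le C\gamma T\,|e|_H|\tilde e|_H.\]
\end{lem}

\begin{proof}
Assume $|e|_H=|\tilde e|_H=1$. Let $c_0$ be $e$ times the $i$-th basis vector, and solve $\cl w_0=c_0$, $w_0(-T)=0$. By Cauchy-Schwarz $|w_0|\le CT^{1/4}$, and by the energy identity $\int|\p_sw_0|^2\le1$. Since $w_0(0,y)=0$ for $y\le\frac12$, it follows that $N_{1/2}(w_0)\le CT^{1/4}$. For the completion, \eqref{eq:cn} and \eqref{eq:ubar} give $[h-\bar\sigma^{-1}c_0]\le C\gamma T$. By \eqref{eq:ibp},
\[\ee\bigg(\Lambda\Big(\eta^j(\tilde e)\int h\cdot\xi-\int\tilde e\,(\bar\sigma^{-\top}h)^j\Big)\,\bigg|\,\cg\bigg)=0.\]
If we replace $h$ by $\bar\sigma^{-1}c_0$, the inner bracket becomes $\cj^{ij}(e\otimes\tilde e)$. By H\"older's inequality and BDG, the error is at most $C\gamma T$ in $L^2$.
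\end{proof}

\subsection{The three-point cancellation}

Two kernels will appear in the expansion of $u_{\ep,x}(\psi)$:
\begin{align*}
Q_1(z,z')&=\varphi(z)\,p(z-z'),\\
Q_2(z,z')&=\chi(z')\Big(\frac1{s'}\uno{y'\le1}-\uno{y'>1}\big(\zeta_1'(y)\p_y+\tfrac12\zeta_1''(y)\big)\Big)p(z-z').
\end{align*}
The second is the kernel of the control $c$ in Lemma \ref{lem:step} for $r=1$ and source $\chi$. Let $\Pi$ be the orthogonal projection onto $H_0^\perp$, and write $\widehat Q=\Pi Q\Pi$.

We will use \eqref{eq:alg} in the following form. Let $\chi_i(s)=P_{|s|}\Psi_i$ for Schwartz functions $\Psi_1,\Psi_2$, and put
\[\mathcal E(s)=-\int\chi\,\big(\chi_1''\chi_2+\chi_1'\chi_2'+\chi_1\chi_2''\big)\,dy.\]
Then
\begin{equation}\label{eq:three}
\frac{d\mathcal E}{ds}=\int\big(\chi''\chi_1''\chi_2+\chi''\chi_1\chi_2''+\chi\chi_1''\chi_2''\big)\,dy.
\end{equation}
Indeed, in Fourier variables with $k_1+k_2+k_3=0$, the trilinear form $\mathcal E(s)$ has symbol $me^{sm}$, where $m=k_1^2+k_1k_2+k_2^2=\frac12\sum k_i^2$. By \eqref{eq:alg} the right side of \eqref{eq:three} has symbol $m^2e^{sm}$.

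\begin{lem}\label{lem:kernels}
Let $T\ge1$.
\begin{enumerate}
\item[(a)] For $l=1,2$ we have $|Q_l|_{\HS}\le CT^{1/4}$. For each $n\ge1$, $Q_l$ is within Hilbert-Schmidt distance $Cn^{-1/12}$ of a kernel of rank at most $Cn$, with $C$ independent of $T$.
\item[(b)] $\widehat Q_2$ is symmetric, and $\big|\widehat Q_1+\widehat Q_1^\top-\widehat Q_2\big|_{\HS}\le CT^{-1/24}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The maps $z\mapsto p(z-\cdot)$ and $z'\mapsto p(\cdot-z')$ into $H$ are bounded by $CT^{1/4}$. They are H\"older continuous of order $\frac12$ for the distance $|\cdot|$, uniformly in $T$. The same is true of $z'\mapsto(\zeta_1'\p_y+\frac12\zeta_1'')p(\cdot-z')$ on $\{y'>1\}$. This follows from Caccioppoli's inequality $|\zeta_1'w'|_H\le C|w|_H$, valid when $w$ solves the heat equation in $\{y<1\}$ with zero initial data.

Split $Q_2$ according to whether $y'\le1$. By \eqref{eq:chi}, $Q_1$ and the two pieces of $Q_2$, seen as $H$-valued functions of one variable, have the form $\alpha(z)V(z)$. Here $|\alpha|\le C\la z\ra^{-12}$ and $V$ is one of the three maps above. This gives the first bound. For small $\rho$, choose a $\rho$-net of the part of the domain where $\la z\ra\le1/\rho$, with at most $C\rho^{-6}$ points. If $\pi(z)$ is the point of the net nearest to $z$, then $|z-\pi(z)|\le C\rho\la z\ra^2$ on the whole domain. So $\alpha(z)V(\pi(z))$ has rank at most $C\rho^{-6}$ and approximates $\alpha V$ within $C\rho^{1/2}$.

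(b) Let $\varphi_i(s)=P_{|s|}\psi_i$, $i=1,2$, be unit vectors from \eqref{eq:perp}. Testing against $\varphi_1$ the equations satisfied by $(s/s')p(\cdot-z')$ and $\zeta_1p(\cdot-z')$, which vanish on $\{0\}\times(-\infty,\frac12]$, we get
\[\int\varphi_1(z)Q_2(z,z')\,dz=-\chi(z')\varphi_1(z').\]
Hence $\la Q_2,\varphi_1\otimes\varphi_2\ra=-\int\chi\varphi_1\varphi_2$, and $\widehat Q_2$ is symmetric. Writing $M=\widehat Q_1+\widehat Q_1^\top-\widehat Q_2$, we have
\begin{equation}\label{eq:M}
\la M,\varphi_1\otimes\varphi_2\ra=\int\big(\varphi\varphi_1W_2+\varphi W_1\varphi_2+\chi\varphi_1\varphi_2\big)\,dz,\qquad W_i(s)=\int_0^{T-|s|}P_{|s|+2r}\psi_i\,dr.
\end{equation}

Take $\Psi_i=W_i(0)$ and $\chi_i(s)=P_{|s|}\Psi_i$. Then $-\Psi_i''=\psi_i-P_{2T}\psi_i$, and $|\chi_i|\le CT^{1/4}$ by Cauchy-Schwarz. The $L^2(\rr)$ norm of $P_r\psi_i$ decreases in $r$, so at $r=T/2$ it is at most $(2/T)^{1/2}$. Therefore $|P_r\psi_i|\le CT^{-3/4}$ pointwise for $r\ge T$. It follows that
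\[|W_i-\chi_i|\le C|s|T^{-3/4},\qquad|\varphi_i+\chi_i''|\le CT^{-3/4}.\]
By these bounds, \eqref{eq:chi} and $|\varphi_i|_H=1$, we may replace $W_i$ by $\chi_i$ and then $\varphi_i$ by $-\chi_i''$ in \eqref{eq:M}, with an error of at most $CT^{-1/2}$. By \eqref{eq:three} the result is $\mathcal E(0)-\mathcal E(-T)$.

Now $|\chi_i''|\le CT^{-3/4}$ on the whole line at $s=-T$. The same bound holds on $[\frac12,\infty)$ at $s=0$, because $\psi_i$ vanishes there. In both cases Landau's interpolation inequality gives $|\chi_i'|\le CT^{-1/4}$. As $\Psi$ is supported in $(2,\infty)$, both $\mathcal E(0)$ and $\mathcal E(-T)$ are $O(T^{-1/2})$. So the operator norm of $M$ is at most $CT^{-1/2}$. Use this for the $Cn$ largest singular values of $M$, and (a) for the others. This gives $|M|_{\HS}^2\le C(nT^{-1}+n^{-1/6})$, and we take $n=\lceil T^{1/2}\rceil$.
\end{proof}

For $T\ge1$, $l=1,2$ and $\Lambda$ as in Lemma \ref{lem:chaos}, we deduce that
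\begin{equation}\label{eq:proj}
\big\|\ee\big(\Lambda\cj^{ij}(Q_l-\widehat Q_l)\,\big|\,\cg\big)\big\|_2\le CT^{-1/24}.
\end{equation}
To see this, replace $Q_l$ by its approximation $Q$ with $n=\lceil T^{1/2}\rceil$, which costs $CT^{-1/24}$. The singular values of $Q$ add up to at most $Cn^{1/2}T^{1/4}\le CT^{1/2}$. Insert the singular value decomposition in $Q-\widehat Q=(1-\Pi)Q+\Pi Q(1-\Pi)$. Each rank one term has a factor in $H_0$, so Lemma \ref{lem:chaos} bounds their total contribution by $C\gamma T^{3/2}\le CT^{-1/2}$.

\subsection{The key estimate}\label{sec:key}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix a unit vector $\theta\in\rr^d$. By the mild form of the equation,
\begin{equation}\label{eq:mild}
Y:=\gamma^{-1}\theta\cdot u_{\ep,x}(\psi)=Y_0+\int\varphi\,\theta\cdot\sigma(u)\xi,\qquad Y_0=\gamma^{-1}\!\int\theta\cdot u(-T,y)\,\varphi(-T,y)\,dy.
\end{equation}
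We must bound $\uno{u(0,0)\in\cs}\ee(Y|\cg)$ by $C\gamma\min\{T,T^{-1}\}^{1/24}$ in $L^2$. We will integrate by parts along a variation close to $a_0\theta\chi$.

\smallskip
\emph{Step 1: the variation at time $-T$.} We choose its value $\omega$ so that the error $\fe=\omega-a_0\theta\chi(-T)$ satisfies
\begin{equation}\label{eq:err}
\sup_y\|\fe(y)\|_4\le C\gamma\Theta^{-2},\qquad[\fe\uno{y\le2}]\le C\gamma T\Theta^{-3}.
\end{equation}
If $T=\ep^{-1/4}$, that is $\gamma=T^{-2}$, we take $\omega=0$, and \eqref{eq:err} follows from \eqref{eq:chi}. In this case $\int\varphi(-T,y)\,dy=0$, \eqref{eq:holder} and \eqref{eq:chi} also give
\begin{equation}\label{eq:Y0}
\|Y_0\|_q\le C\int|y|^{1/2}|\varphi(-T,y)|\,dy\le C\gamma^2.
\end{equation}

Otherwise the data are diffusive and $-T$ is the initial time. In the new coordinates $f=u(-T)$ solves $df=\gamma\varsigma\,dB$, where $\varsigma=\uno{U}\sigma(f)$ and $U$ is an interval of length $L\gamma^{-2}$ containing $[-\gamma^{-2},\gamma^{-2}]$. We vary $dB$ in the adapted direction $k(y)=\chi'(-T,y)\,\varsigma(y)^\top\theta$. Then
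\[\int k\cdot dB=\gamma^{-1}\int\chi'(-T,y)\,\theta\cdot df(y)=Y_0.\]
Let $\gamma\omega$ be the derivative of $f$ in this direction. It satisfies
\[\fe(y)=\int_{-\infty}^y(\varsigma\varsigma^\top-a_0)\theta\,\chi'(-T,\cdot)+\gamma\int_{-\infty}^y\uno{U}\big(D\sigma(f)\omega\big)\,dB.\]
We have $\|\varsigma\varsigma^\top(y)-a_0\|_4\le C\gamma\la(-T,y)\ra^{1/2}$. This holds by \eqref{eq:ubar} on $U$, and because $\gamma|y|^{1/2}\ge1$ off $U$. Use BDG, the bound $|\omega|\le|\fe|+C|\chi(-T)|$, and Gronwall's inequality, noting that $\gamma^2|U|=L$. We obtain
\[\|\fe(y)\|_4\le C\gamma\int_{-\infty}^y\la(-T,\cdot)\ra^{1/2}|\chi'(-T,\cdot)|+C\gamma\Big(\int_{-\infty}^y\chi(-T,\cdot)^2\Big)^{1/2}.\]
Now \eqref{eq:err} follows from \eqref{eq:chi}.

\smallskip
\emph{Step 2: integration by parts.} Define
\[w_*(s)=\frac{|s|}TP_{s+T}(\fe\uno{y\le2})+\zeta_2P_{s+T}(\fe\uno{y>2}),\qquad c_*=\cl w_*.\]
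Explicitly, $c_*=-T^{-1}P_{s+T}(\fe\uno{y\le2})-(\zeta_2'\p_y+\frac12\zeta_2'')P_{s+T}(\fe\uno{y>2})$. Since $\zeta_2'$ is supported in $[1,\frac32]$, \eqref{eq:err} gives
\begin{equation}\label{eq:star}
N_1(w_*)\le C\gamma\Theta^{-2},\qquad[c_*]\le C\gamma T^{1/2}\Theta^{-2}.
\end{equation}
Let $w_0=a_0\theta\chi+w_*$ and $c_0=a_0\theta\varphi+c_*$. Then $w_0(-T)=\omega$ and $N_1(w_0)\le C$. Let $(w,c)$ be the completion, with $r=1$, and $h=\sigma(u)^{-1}c$.

In the first case of Step 1, \eqref{eq:ibp} gives $\ee(\int h\cdot\xi\,|\,\cg)=0$. In the second case $\gamma w$ is the derivative of $u$ when $(B,\xi)$ is varied in the direction $(k,h)$. The same formula for the pair gives $\ee(Y_0+\int h\cdot\xi\,|\,\cg)=0$. Subtracting from \eqref{eq:mild}, we get
\begin{equation}\label{eq:R}
\ee(Y|\cg)=\ee\Big(\int R\cdot\sigma(u)^{-\top}\xi\,\Big|\,\cg\Big),\qquad R=(a(u)-a_0)\theta\varphi-c_*-\sum_{n\ge1}c_n,
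\end{equation}
up to the negligible error \eqref{eq:Y0} in the first case.

If $T\le1$, then \eqref{eq:ubar}, \eqref{eq:cn} and \eqref{eq:star} give $[R]\le C\gamma T^{1/4}$, and we are done. From now on $T\ge1$.

\smallskip
\emph{Step 3: expansion.} Introduce the bounded $\cf_{-T}$-measurable matrices
\[A_1^{ij}=\sum_k\Gamma^{ikj}(v)\theta_k,\qquad A_2=\big(D\sigma(v)(a_0\theta)\big)\sigma(v)^\top,\qquad A=A_2+A_2^\top.\]
Note that $A^{ij}=\sum_k\Gamma^{ijk}(v)\theta_k$, and that $A_1\alpha=\big(Da(v)(a_0\alpha)\big)\theta$ for $\alpha\in\rr^d$.

By the third bound in \eqref{eq:ubar}, $[(a(\bar u)-a_0)\theta\varphi]\le C\gamma T^{-1/4}$. We also have $u(z)-\bar u(z)=\gamma\int p(z-\cdot)\sigma(u)\bar\sigma^\top\eta$. Replace $\sigma(u)\bar\sigma^\top$ by $a_0$ and use Taylor's formula for $a$. The first two bounds in \eqref{eq:ubar} give
\[\Big[(a(u)-a(\bar u))\theta\varphi-\gamma\int Q_1(\cdot,z')A_1\eta(dz')\Big]\le C\gamma^2T^{1/2}.\]

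The control $c_1$ depends linearly on its source $F=\gamma D\sigma(u)w_0$. By \eqref{eq:ubar}, \eqref{eq:chi} and \eqref{eq:star}, $N_1(F-\gamma\chi A_2\bar\sigma^{-\top})\le C\gamma^2T^{1/4}$. So Lemma \ref{lem:step} gives
\[\Big[c_1-\gamma\int Q_2(\cdot,z')A_2\eta(dz')\Big]\le C\gamma^2T.\]
Also $\sum_{n\ge2}[c_n]\le C\gamma^2T$ and $[c_*]\le C\gamma T^{-3/2}$.

Having replaced $R$ in \eqref{eq:R} by $\gamma\int(Q_1A_1-Q_2A_2)\eta$, we may replace $\sigma(u)^{-\top}\xi$ by $\eta$. By \eqref{eq:ubar} and Lemma \ref{lem:kernels}(a) this costs $C\gamma^2T^{1/2}$ in $L^2$. The kernels are supported on $\{s'<s\}$, so the resulting iterated It\^o integrals are the $\cj^{ij}$. Since $\gamma\le T^{-2}$, we have shown that
\begin{equation}\label{eq:exp}
\bigg\|\ee(Y|\cg)-\gamma\,\ee\Big(\sum_{i,j}\big(A_1^{ij}\cj^{ij}(Q_1)-A_2^{ij}\cj^{ij}(Q_2)\big)\,\Big|\,\cg\Big)\bigg\|_2\le C\gamma T^{-1/4}.
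\end{equation}

\smallskip
\emph{Step 4: cancellation.} By \eqref{eq:proj} we may replace $Q_l$ by $\widehat Q_l$ in \eqref{eq:exp}, at a cost of $C\gamma T^{-1/24}$. Since $\widehat Q_2$ and $A$ are symmetric, the sum then equals
\[\frac12\sum_{i,j}A^{ij}\cj^{ij}\big(\widehat Q_1+\widehat Q_1^\top-\widehat Q_2\big)+\sum_{i,j}(A_1-A)^{ij}\cj^{ij}(\widehat Q_1).\]
The first term is $O(T^{-1/24})$ in $L^2$ by Lemma \ref{lem:kernels}(b). The event $\{u(0,0)\in\cs\}$ belongs to $\cg$. On it, $|A_1-A|\le C|u(0,0)-v|$, because $\Gamma$ is Lipschitz and is fully symmetric at $u(0,0)$. So on this event the second term has $L^2$ norm at most $C\gamma T^{1/2}\le CT^{-3/2}$.
\end{proof}

\subsection{A cubic statistic}\label{sec:cubic}

Fix a non-zero admissible $\Psi_1$ supported in $(0,1)$. Put $\psi_1=-\Psi_1''$, $\chi_1(s)=P_{|s|}\Psi_1$ and $\varphi_1(s)=P_{|s|}\psi_1$. We can choose an admissible $\Psi$ supported in $(2,\infty)$ for which
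\[\kappa:=\int_{-\infty}^0\!\int\chi\varphi_1^2\,dy\,ds\ne0.\]
Otherwise the positive integrable function $\int_0^\infty P_r\big((P_r\psi_1)^2\big)dr$ would be a polynomial on $(2,\infty)$. Since $\Psi$ and $\Psi_1$ have disjoint supports, \eqref{eq:three} with $\chi_2=\chi_1$ gives
\begin{equation}\label{eq:kappa}
\int_{-\infty}^0\!\int\varphi\varphi_1\chi_1\,dy\,ds=-\kappa/2.
\end{equation}
Let $\Delta^{ijk}=\Gamma^{ijk}-\frac12\Gamma^{ikj}-\frac12\Gamma^{jki}$. This is $\frac32$ times the difference between $\Gamma$ and its symmetrization, so it vanishes exactly on $\cs$. For indices $i,j,k$ and a compact interval $I'$ in the interior of $I$, define
\[S_\ep=\ep^{-2}\int_{I'}u^i_{\ep,x}(\psi_1)\,u^j_{\ep,x}(\psi_1)\,u^k_{\ep,x}(\psi)\,dx,\qquad S=\kappa\int_{I'}\Delta^{ijk}(u(t,x))\,dx.\]
For small $\ep$ we regard these as functions of the path $u(t,\cdot)|_I$.

\begin{prop}\label{prop:cubic}
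Let $\nu$ be the law of $u(t,\cdot)|_I$, $t>0$. As $\ep\to0$, $S_\ep$ converges weakly to $S$ in $L^2(\nu)$ and weakly to $0$ in $L^2(\mu)$.
\end{prop}

\begin{proof}
We start with $\nu$, and use the rescaled notation around each $x$, with $T=\ep^{-1/4}$. Let $\cl X=\bar\sigma\xi$ and $\cl V=(D\sigma(\bar u)X)\xi$, both starting from zero at time $-T$. By BDG and Taylor's formula,
\[\|u-\bar u-\gamma X-\gamma^2V\|_q\le C\gamma^3T^{3/4}.\]
Test at time $0$ against $\psi$ or $\psi_1$. Then $\bar u$ contributes $O(\gamma^3)$ by \eqref{eq:Y0}, $X$ is $O(1)$ and $V$ is $O(T^{1/4})$, in every $L^q$. Hence, in $L^2$,
\[S_\ep=\int_{I'}\big(\gamma^{-1}G_3(x)+G_4(x)\big)\,dx+O(\gamma T^{3/4}).\]
Here $G_3=X^i(\psi_1)X^j(\psi_1)X^k(\psi)$, and $G_4$ is the sum of the three products obtained from $G_3$ by replacing one $X$ by $V$.

Condition on $\cf_{-T}$, which is the same $\sigma$-field for all $x$. Then $G_3$ is centered. Every Wick pairing in $G_3(x)G_3(x')$ links $x$ to $x'$ at least once, so by \eqref{eq:chi} its mean is at most $C(1+|x-x'|/\ep)^{-2}$ in absolute value. Thus $\gamma^{-1}\int G_3$ is bounded in $L^2$.

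By \eqref{eq:chi} and the Gaussian decay of $p$, deleting the noise in $\{|y|>T\}$ changes $G_4(x)$ by $o(1)$ in $L^2$. After this deletion, $G_4(x)$ and $G_4(x')$ are conditionally independent when $|x-x'|>2\ep T$. As $\ep T\cdot T^{1/2}\to0$, the integral $\int G_4$ is within $o(1)$ of its conditional mean.

To compute this mean we may freeze the coefficients at $v$, with error $O(\gamma T^{1/2})$ by \eqref{eq:ubar}. The covariance of $X(z)$ and $X(\psi)$ is then $a_0(\chi(z)+o(1))$, uniformly in $z$, and likewise for $\psi_1$. By Wick's formula and $\p_la=(\p_l\sigma)\sigma^\top+\sigma(\p_l\sigma)^\top$, the conditional mean of $G_4(x)$ is
\[\Gamma^{ijk}(v)\int\chi\varphi_1^2+\big(\Gamma^{ikj}(v)+\Gamma^{jki}(v)\big)\int\varphi\varphi_1\chi_1+o(1).\]
By \eqref{eq:kappa} this equals $\kappa\Delta^{ijk}(v)+o(1)$.

In the original coordinates, we have shown that $S_\ep$ is bounded in $L^2$ and that $\ee(S_\ep|\cf_{t-\ep^2T})\to S$ in $L^2$. So $\ee(G(S_\ep-S))\to0$ for all $G\in L^2(\cf_s)$ with $s<t$. Since $u(t,\cdot)$ is measurable with respect to $\bigvee_{s<t}\cf_s$, weak convergence follows.

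Under $\mu$ the path is the martingale $f$ of \eqref{eq:f}, and $f_{\ep,x}(\psi)=\int\Psi'(\frac{y-x}\ep)\,df(y)$. Hence $S_\ep=\int R_\ep\,df^k$, where
\[R_\ep(y)=\ep^{-2}\int_{I'}f^i_{\ep,x}(\psi_1)f^j_{\ep,x}(\psi_1)\,\Psi'\big(\tfrac{y-x}\ep\big)\,dx.\]
This process is bounded in $L^2$. It is adapted, because the support of $\Psi_1$ lies to the left of that of $\Psi$. Let $\Psi$ be supported in $(2,r)$, and condition on $B$ up to $y-r\ep$. The product of the first two factors has conditional mean $\ep\,a^{ij}(f(y-r\ep))\int(\Psi_1')^2+O(\ep^{3/2})$, whose main term does not depend on $x$. Since $\int\Psi'=0$, the conditional mean of $R_\ep(y)$ is $O(\ep^{1/2})$, unless $y$ is within $r\ep$ of an endpoint of $I'$. Testing against bounded continuous adapted processes shows that $R_\ep\to0$ weakly. Stochastic integration is a bounded linear map, so $S_\ep\to0$ weakly.
\end{proof}

\subsection{Proofs of the theorems}\label{sec:end}

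\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce to regular coefficients. By a measurable polar decomposition, $\sigma(u)\xi=a(u)^{1/2}\xi'$, where $\xi'$ is an adapted rotation of $\xi$ and is therefore a white noise. So we may assume $\sigma=a^{1/2}$. Given a compact $K\subset\co$, take $\vartheta\in C_c^\infty(\co;[0,1])$ equal to one near $K$. Then $\tilde\sigma=\vartheta\sigma+(1-\vartheta)\mathrm{Id}$ is regular. Passing from $\sigma$ to $\tilde\sigma$ changes neither $\cs\cap K$ nor the restriction of $\bD_I$ to $C(I,K)$. Countably many sets $C(I,K)$ cover $C(I,\co)$. By Proposition \ref{prop:loc} it is thus enough to treat regular $\sigma$, with $b=0$ and initial data of either kind.

\smallskip
(i) Choose $\varrho\in C_c^\infty((2,3))$ with $\int y^j\varrho(y)\,dy=\delta_{j1}$ for $0\le j\le13$, and put $D_\ep(x)=\ep^{-1}u_{\ep,x}(\varrho)$. This is the derivative of a mollification of $u(t,\cdot)$. Moreover
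\[D_\ep(x)-D_{2\ep}(x)=\ep^{-1}u_{\ep,x}(\psi),\qquad\psi(y)=\varrho(y)-\tfrac14\varrho(y/2).\]
The moments of $\psi$ up to order $13$ vanish, so Proposition \ref{prop:key} applies to it. The factors $\min\{T,T^{-1}\}^{1/24}$ are summable over $\ep=2^{-n}\ep_0$, with a sum bounded uniformly in $t$.

Let $E_x\in\cg_x$ be the event that $u(t,[x_0,x])\subset\cs$. Along this sequence of $\ep$, the limit
\begin{equation}\label{eq:beta}
\beta(x)=\lim_{\ep\to0}\uno{E_x}\ee\big(D_\ep(x)\,\big|\,\cg_x\big)\quad\text{exists in }L^2,\qquad\|\beta(x)\|_2\le C.
\end{equation}
The convergence is uniform in $x$, so we can take $\beta$ progressively measurable. The constant has the same uniformity as in Proposition \ref{prop:key}.

Let $\tau=\inf\{x\ge x_0:u(t,x)\notin\cs\}$. For $x<x'$ in $I$ and bounded $\cg_x$-measurable $G$,
\[\ee\Big(G\big(u(t,x'\wedge\tau)-u(t,x\wedge\tau)\big)\Big)=\lim_{\ep\to0}\ee\Big(G\int_x^{x'}\uno{E_y}D_\ep(y)\,dy\Big)=\ee\Big(G\int_x^{x'}\beta(y)\,dy\Big).\]
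Thus $u(t,x\wedge\tau)-\int_{x_0}^x\beta$ is a continuous martingale. By Lemma \ref{lem:basic} its bracket is $\int_{x_0}^{x\wedge\tau}a(u(t,y))\,dy$. Continue $u(t,\cdot)$ after $\tau$ as a driftless diffusion driven by an independent Brownian motion. By L\'evy's characterization, the resulting process satisfies $dU=\beta\,dx+\sigma(U)\,dB$ for a Brownian motion $B$.

By Girsanov's theorem (see \cite{Fol}), the relative entropy of the law of $U$, with respect to the driftless diffusion with the same initial law, is at most
\begin{equation}\label{eq:ent}
\frac12\,\ee\int_I|\sigma(U)^{-1}\beta|^2dx\le C|I|.
\end{equation}
The initial law has a density by Lemma \ref{lem:basic}. So the law of $U$ is absolutely continuous with respect to $\bD_I$. Since $U=u(t,\cdot)$ on $E_{x_1}$, this proves (i).

\smallskip
(ii) Apply Mazur's lemma to Proposition \ref{prop:cubic}, in the space $L^2(\nu)\oplus L^2(\mu)$. We obtain a sequence of convex combinations of the $S_\ep$ which converges to $S$ $\nu$-almost surely and to $0$ $\mu$-almost surely. So the restriction of $\nu$ to $\{S\ne0\}$ is singular with respect to $\mu$, and hence to $\bD_I$. A continuous path which is not contained in $\cs$ has $S\neq0$ for some $i,j,k$ and some $I'$ with rational endpoints. There are countably many such choices.
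\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Here $\cs=\co$. Under $\bD_I$, It\^o's formula shows that $\int_{z_0}^{U(x)}dz/\sigma(z)$ is a Brownian motion with drift $-\frac12\sigma'(U)$. The drift is bounded while $U$ stays in a compact subset of $\co$. The first claim follows from Theorem \ref{thm:main}(i) and Girsanov's theorem. The second is Girsanov's decomposition of a probability law which is absolutely continuous with respect to Wiener measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Since $\cs=\rr^d$, absolute continuity, the It\^o decomposition and the bounds were obtained above, in \eqref{eq:beta} and \eqref{eq:ent}. It remains to show that a null set $E$ for the law of $u(t,\cdot)|_I$ is $\mu$-null.

Let $\tilde u$ be the solution with diffusive data, and let $\nu_s$ be the law of $\tilde u(s,\cdot)|_I$. Apply Proposition \ref{prop:loc} with the roles of $u$ and $\tilde u$ exchanged and with $K$ increasing to $\rr^d$. It gives $\nu_s(E)=0$ for every $s>0$.

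Let $\pi_s$ be the law on $I=[2,L-1]$ of the driftless diffusion started at $x=1$ from $\tilde u(s,1)$. By \eqref{eq:ent}, applied on $[1,L-1]$, the relative entropy of $\nu_s$ with respect to $\pi_s$ is bounded uniformly in $s$. So for every Borel set $F$,
\[\nu_s(F)\log\big(1/\pi_s(F)\big)\le C.\]
As $s\to0$ we have $\nu_s\to\mu$ weakly, by \eqref{eq:holder}. We also have $\pi_s(F)\to\mu(F)$ for every Borel set $F$, by the strong Feller property of the diffusion. Hence, for any open $G\supset E$ with $\mu(G\setminus E)<1$,
\[\mu(E)\le\mu(G)\le\liminf_{s\to0}\nu_s(G)=\liminf_{s\to0}\nu_s(G\setminus E)\le\frac C{\log\big(1/\mu(G\setminus E)\big)}.\]
By outer regularity the right side can be made arbitrarily small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183 (1997).

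\bibitem{Bis} J.-M. Bismut. Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions. \emph{Z. Wahrsch. Verw. Gebiete} 56 (1981).

\bibitem{CH} I. Corwin and A. Hammond. KPZ line ensemble. \emph{Probab. Theory Related Fields} 166 (2016).

\bibitem{Dau} D. Dauvergne. Wiener densities for the Airy line ensemble. arXiv:2302.00097.

\bibitem{DP} D. A. Dawson and E. A. Perkins. Long-time behavior and coexistence in a mutually catalytic branching model. \emph{Ann. Probab.} 26 (1998).

\bibitem{Fol} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Lecture Notes in Control and Inform. Sci. 69, Springer, 1985.

\bibitem{FKM} M. Foondun, D. Khoshnevisan and P. Mahboubi. Analysis of the gradient of the solution to a stochastic heat equation via fractional Brownian motion. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3 (2015).

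\bibitem{FP} N. Fournier and J. Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli} 16 (2010).

\bibitem{FH} T. Funaki and M. Hoshino. A coupled KPZ equation, its two types of approximations and existence of global solutions. \emph{J. Funct. Anal.} 273 (2017).

\bibitem{GK} Y. Gu and T. Komorowski. The Gaussian structure of a perturbed KPZ. arXiv:2606.07353.

\bibitem{GQ} Y. Gu and J. Quastel. Integration by parts and invariant measure for KPZ. Preprint, 2024.

\bibitem{HKN} M. Hairer, S. Kusuoka and H. Nagoji. Singularity of solutions to singular SPDEs. Preprint, 2024.

\bibitem{HM} M. Hairer and J. Mattingly. The strong Feller property for singular stochastic PDEs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).

\bibitem{HP} M. Hairer and \'E. Pardoux. A Wong-Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67 (2015).

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986).

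\bibitem{MRS} J. C. Mattingly, M. Romito and L. Su. The Gaussian structure of the singular stochastic Burgers equation. \emph{Forum Math. Sigma} 10 (2022).

\bibitem{Nua} D. Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

\bibitem{PT} J. Posp\'{\i}\v{s}il and R. Tribe. Parameter estimates and exact variations for stochastic heat equations driven by space-time white noise. \emph{Stoch. Anal. Appl.} 25 (2007).

\bibitem{QR} J. Quastel and D. Remenik. Local Brownian property of the narrow wedge solution of the KPZ equation. \emph{Electron. Commun. Probab.} 16 (2011). arXiv:1105.0952.

\bibitem{SV} S. Sarkar and B. Vir\'ag. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. \emph{Ann. Probab.} 49 (2021).

\bibitem{TS} P. Tassopoulos and S. Sarkar. The KPZ fixed point and Brownian motion share the same null sets. arXiv:2604.03358.

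\bibitem{Walsh} J. B. Walsh. An introduction to stochastic partial differential equations. Lecture Notes in Math. 1180, Springer, 1986.

\bibitem{Wang} F.-Y. Wang. Harnack inequality for SDE with multiplicative noise and extension to Neumann semigroup on nonconvex manifolds. \emph{Ann. Probab.} 39 (2011).

\end{thebibliography}

\end{document}
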